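\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newcommand{\M}{{\cal M}}
\newcommand{\Nb}{{\rm Nb}}
\newcommand{\dir}{{\rm dir}}
\newcommand{\poly}{{\rm poly}}
\newcommand{\head}[1]{\bigskip\bigskip\noindent{\bf #1}\nopagebreak\bigskip}
\newcommand{\pf}{\noindent{\it Proof. }}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\bf Schur multipliers and the Baum-Connes conjecture}
\centerline{\bf for hyperbolic and relatively hyperbolic groups}

\head{0. Introduction.}

Groups are locally compact and second countable, and coefficient algebras are separable. To a group $G$ and a $G$-$C^*$-algebra $A$, Baum, Connes and Higson [BCH] attach an assembly map
$$K_*^G({\bf E}G,A)\rightarrow K_*(C^*_r(G,A)).$$
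The conjecture with coefficients in $A$ asserts that this map is bijective. The conjecture {\it with coefficients} asserts it for every $A$, and is inherited by closed subgroups.

For groups of negative curvature the situation is as follows.

(i) The conjecture with coefficients holds for $SO_0(n,1)$ and $SU(n,1)$ [K][JK], and for all groups with the Haagerup property [HK].

(ii) For $Sp(n,1)$ and $F_{4(-20)}$ it was announced by Julg [J1][J2]. The paper [J2] constructs a Fredholm module from the Bernstein-Gelfand-Gelfand complex and sketches the rest of the proof. In [JN] this is described as a programme resting on two further statements.

(iii) Lafforgue [L3] proved it for groups acting properly on a uniformly locally finite hyperbolic graph. This covers totally disconnected hyperbolic groups, but no noncompact connected group.

(iv) For relatively hyperbolic groups, the known results restrict the peripheral subgroups. Nishikawa and Petrosyan [NP] assume that they are residually finite and satisfy the conjecture with coefficients and with finite wreath products, and obtain the same form of the conjecture for $G$. Lajoinie-Dodel [LD] obtains the case $A={\bf C}$ for a class of peripheral subgroups containing the CAT(0) groups with rapid decay. The analogue of the general theorem of Bartels [B] on the Farrell-Jones conjecture is left open in [NP].

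We prove the following.

\begin{theorem}\label{main}
1) Every locally compact Gromov hyperbolic group satisfies the Baum-Connes conjecture with coefficients.

2) Let $G$ be a countable group, hyperbolic relative to subgroups $P_1,\dots,P_m$, and let $A$ be any $G$-$C^*$-algebra. Then $G$ satisfies the conjecture with coefficients in $A$ if and only if every $P_i$ does. Whether or not they do, there is a long exact sequence
$$\cdots\rightarrow\bigoplus_iK_*^{P_i}({\bf E}P_i,A)\rightarrow K_*^G({\bf E}G,A)\oplus\bigoplus_iK_*(C^*_r(P_i,A))\rightarrow K_*(C^*_r(G,A))\rightarrow\cdots$$
\end{theorem}

Part 1 contains the main theorem of [J2], and our proof does not depend on that paper. For its totally disconnected case we quote [L3].

Part 2 makes no assumption on the $P_i$, and it applies to each $A$ separately, in particular to $A={\bf C}$. The peripheral terms cannot be omitted, since some groups violate the conjecture with coefficients [HLS]. The proof of part 2 does not use [L3], so for $m=0$ it is also a new proof of Lafforgue's theorem for discrete hyperbolic groups.

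We obtain nothing for simple Lie groups of real rank at least 2. In view of strong property $T$ [L2] and of the rigidity of Schur multipliers [LS], we do not expect the method to reach them.

\head{1. $K$-theory and tame complexes.}

\noindent{\bf 1.1 Reduction to a vanishing statement.}

\bigskip
We use the following results of Meyer and Nest [MN]. Call a $G$-$C^*$-algebra {\it $H$-contractible} if it is $KK_H$-equivalent to $0$, and {\it weakly contractible} if this holds for all compact subgroups $H$. Both properties are stable under tensor product with any $G$-$C^*$-algebra.

There is an exact triangle ${\sf P}\rightarrow{\bf C}\rightarrow{\sf N}$ in $KK_G$, with ${\sf N}$ weakly contractible, such that the assembly map is the map
$$K_*(C^*_r(G,{\sf P}\otimes A))\rightarrow K_*(C^*_r(G,A)).$$
Its restriction to a closed subgroup is the corresponding triangle for that subgroup. The left hand side vanishes when $A$ is weakly contractible.

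Thus the conjecture with coefficients in $A$ means that $K_*(C^*_r(G,{\sf N}\otimes A))=0$. The conjecture with coefficients means that $K_*(C^*_r(G,A))=0$ for all weakly contractible $A$. By [HK] this is so for amenable groups.

\head{1.2 Idea of the proof.}

As in [JK] and [J2], we deform the trivial representation to a Fredholm module over a compactification of the space on which $G$ acts. As in [L1] and [L3], the deformation conjugates a resolution of the trivial representation by $e^{t\rho}$, where $\rho$ is a smoothed distance. The use of small exponential weights goes back to Higson, Julg and Lafforgue (see [L2]).

The hard point in [J2] and [L3] is to find suitable Hilbert norms. We use instead a norm of injective tensor type, for which the reduced crossed product acts contractively for a trivial reason. Bounding an operator then amounts to bounding Schur multipliers. In a hyperbolic space this can be done with a loss which is polynomial in the distance, by an idea of Ozawa [O]. We arrange that commutators decay exponentially, so that this loss is harmless.

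We write $C$ and $c$ for positive constants which may change from line to line, and $\poly(n)$ for a bound of the form $C(1+n)^k$.

\head{1.3 Tame operators.}

Let $G$ be unimodular and $B=C^*_r(G,A)$. Represent $A$ faithfully on a Hilbert space $\mathfrak H$, and $B$ on $E=L^2(G,\mathfrak H)$ by
$$(a\eta)(x)=x(a)\eta(x),\qquad (U_g\eta)(x)=\eta(xg).$$
Put $B^+=B+{\bf C}1$.

Let $V=V_{-1}\oplus\dots\oplus V_N$ be an augmented complex of compactly supported chains on a $G$-space, with $V_{-1}={\bf C}$. The chains will be simplicial in chapter 2, and currents in 3.3. We assume that $V$ has a norm for which the action of $G$ is continuous and uniformly bounded.

We are also given a function $\rho\geq0$ on the underlying space. It acts on $V$ by multiplication, and by $0$ on $V_{-1}$. Let $V^{(n)}$ be the space of chains supported in $\{\rho\leq n\}$. We assume that each compact subset of $G$ maps $V^{(n)}$ into $V^{(n+r)}$, for some $r$ independent of $n$.

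For $\varphi\in V^*$ and $v\in V$, let $m(\varphi,v)$ be multiplication by the function $x\mapsto\varphi(xv)$ on $E$. Put
$$\Big\Vert\sum v_i\otimes b_i\Big\Vert_0=\sup_{\Vert\varphi\Vert\leq1}\Big\Vert\sum m(\varphi,v_i)b_i\Big\Vert\qquad(v_i\in V,\ b_i\in{\cal L}(E)).$$
Let $\M_0$ be the completion of $V\otimes{\cal L}(E)$, and $\M^{(n)}$ the closure of $V^{(n)}\otimes{\cal L}(E)$. For $s>0$, let $\M_s\subset\M_0$ be the Banach space of sums $\sum\xi_n$ with $\xi_n\in\M^{(n)}$, normed by the infimum of $\sum e^{sn}\Vert\xi_n\Vert_0$.

\begin{lemma}\label{fell}
For $f\in C_c(G,A)$ put $\pi(f)=\int g\otimes f(g)U_g\,dg$. The norm of $\pi(f)$ on $\M_s$ is at most $e^{sr}\Vert f\Vert_B$, where $r$ depends only on the support of $f$.
\end{lemma}

\pf We have $m(\varphi,gv)U_g=U_gm(\varphi,v)$. So $\pi(f)$ multiplies each operator $\sum m(\varphi,v_i)b_i$ on the left by $f$. It also maps $\M^{(n)}$ into $\M^{(n+r)}$.

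\medskip
For an operator $T$ on $V$, we write $T$ also for $T\otimes1$, and $\Vert T\Vert_0$ for its norm on $\M_0$. Put $g(T)=gTg^{-1}$. Since $g\otimes U_g$ is an isometry, $\Vert g(T)\Vert_0=\Vert T\Vert_0$.

The {\it tests} of $T$ are the maps $x\mapsto\varphi\circ x(T)$ with $\Vert\varphi\Vert\leq1$. For a map $\Phi:G\rightarrow V^*$, let $\Vert\Phi\Vert_\pi$ be the infimum of the $M$ such that $\Phi(x)={\mathbb E}[f(x)\varphi']$, for a random function $f$ with $|f|\leq1$ and a random $\varphi'$ with $\Vert\varphi'\Vert\leq M$. If a test of $T$ has this form, then $m(\varphi,Tv)={\mathbb E}[f\,m(\varphi',v)]$. Hence
\begin{equation}\label{test}
\Vert T\Vert_0\leq\sup\{\Vert\Phi\Vert_\pi:\ \Phi\hbox{ a test of }T\}.
\end{equation}

We make one more assumption.

\medskip
\noindent(H) {\it For some $k$, $\Vert F(\rho)\Vert_0\leq\poly(n)\Vert F\Vert_{C^k}$ for all smooth $F$ supported in $[-1,n]$.}
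\medskip

Fix a smooth partition of unity $\psi_n=\psi(\rho-n)$, $n\geq0$, with $\psi$ supported in $]-1,1[$.

\begin{definition}
An operator $T$ on $V$ is {\rm tame} if $TV^{(n)}\subset V^{(n+C)}$ and $\Vert T\psi_n\Vert_0\leq\poly(n)$. It is {\rm finite} if it is a finite sum of operators $\ell(\cdot)v$, where $\ell\otimes1:\M_s\rightarrow{\cal L}(E)$ is bounded for all $s>0$. It is {\rm $\alpha$-negligible} if, for every $s>0$, it is a limit of finite operators in ${\cal L}(\M_s,\M_\alpha)$.
\end{definition}

A tame $T$ has norm at most $\poly(n)$ on $\M^{(n)}$, so it maps $\M_s$ boundedly to $\M_{s'}$ for $s'<s$. This map is well defined: if $\sum\xi_n=0$, the $n$-th partial sum lies in $\M^{(n)}$ and has norm $O(e^{-sn})$. Continuity of a family of tame operators refers to the norms of all these maps.

Tame operators form a $G$-invariant algebra. The product, in either order, of a tame and an $\alpha$-negligible operator is $\alpha'$-negligible for $\alpha'<\alpha$. Note also that $\sum_{m\leq n}\psi_m$ tends to $1$ in ${\cal L}(\M_\alpha,\M_{\alpha'})$.

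\begin{lemma}\label{witten}
If $T$ is tame, then $T_t=e^{t\rho}Te^{-t\rho}$, $t\geq0$, is a continuous family of tame operators. For bounded $t$, $\Vert T_t\psi_n\Vert_0\leq\poly(n)\Vert T\psi_n\Vert_0$, where the polynomial depends on $T$ only through the constant $C$ in $TV^{(n)}\subset V^{(n+C)}$.
\end{lemma}

\pf On the support of the kernel of $T\psi_n$, the increment of $\rho$ lies in $[-n-1,C+1]$. Let $F(r)$ be $e^{tr}$ times a standard cut-off equal to $1$ near this interval. Then
$$T_t\psi_n=\int\widehat F(\theta)\,e^{i\theta\rho}\,T\psi_n\,e^{-i\theta\rho}\,d\theta .$$
Both exponentials may be cut off at $\rho=n+C+3$. By (H) they then have norm at most $\poly(n)(1+|\theta|)^k$. Finally, $\int|\widehat F(\theta)|(1+|\theta|)^{2k}d\theta\leq\poly(n)$, and the same holds for the derivative of $F$ in $t$.

\head{1.4 A criterion.}

\begin{theorem}\label{crit}
Let $\partial_t$ and $h_t$, $0\leq t\leq1$, be continuous families of tame operators of degrees $-1$ and $1$, with $\partial_t^2=0$ and $\partial_th_t+h_t\partial_t=1$. Assume the following, for every $A$.

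a) $\partial_0$ commutes with $G$.

b) For $g$ in any given compact set there is $\alpha>0$ such that $g(\partial_t)-\partial_t$ is $\alpha$-negligible, and is continuous in $(t,g)$ in each ${\cal L}(\M_s,\M_\alpha)$.

c) The spaces $V_p$ have $G$-invariant Hilbert completions $\bar V_p$ on which $\partial_1$ and $h_1$ are bounded and $g\mapsto g(\partial_1)$ is norm continuous. The finite approximations of $g(\partial_1)-\partial_1$ can be chosen to converge in ${\cal L}(\bar V)$ too.

d) For some compact metrizable $G$-space $Z$, the $\bar V_p$, $p\geq0$, carry unital covariant representations of $C(Z)$ which commute with $\partial_1$ modulo compact operators.

Then $K_*(C^*_r(G,A))\rightarrow K_*(C^*_r(G,C(Z)\otimes A))$ is injective for every $A$.
\end{theorem}

\pf After suspending $A$ and passing to matrices, it suffices to treat the class in $K_1(B)$ of an invertible $u=1+f$ with $f\in C_c(G,A)$. Choose $u'$ of the same form with $\Vert uu'-1\Vert<1/2$ and $\Vert u'u-1\Vert<1/2$. By lemma \ref{fell} and a Neumann series, $\pi(u)$ is invertible on $\M_s$ for all $s\leq s_0$, where $s_0>0$. We take $s_0\leq\alpha$, with $\alpha$ given by b) for the support of $f$. We write $u$ for $\pi(u)$, and let $\M$ be the closure of $V\otimes B^+$ in $\M_{s_0/2}$.

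\medskip
{\it The index.} Let ${\cal K}$ be the closure of the set of operators $R=\sum v_i\otimes\omega_i(\cdot)$ on $\M$. Here the $v_i\in V$ are finitely many independent vectors, and the $\omega_i:\M\rightarrow B^+$ are bounded and right $B^+$-linear.

If $1+R$ is invertible, so is its restriction to ${\rm span}(v_i)\otimes B^+$, which is the matrix $(\delta_{ij}+\omega_i(v_j\otimes1))$. Enlarging the span gives a block triangular matrix with the same class in $K_1(B^+)=K_1(B)$. This class is constant along segments of such invertible operators. Approximating paths by piecewise linear ones, we get a homotopy invariant ${\rm ind}(w)\in K_1(B)$ of invertible elements $w\in1+{\cal K}$.

\medskip
{\it The commutator.} We have
$$c_t=u\partial_t-\partial_tu=\int(g(\partial_t)-\partial_t)\,g\otimes f(g)U_g\,dg.$$
By b) and a partition of unity $(\chi_j)$ on $G$, $c_t$ is a limit in each ${\cal L}(\M_s,\M_{s_0})$ of sums $\sum R_j\pi(\chi_jf)$ with $R_j$ finite. It is continuous in $t$.

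A word in $u^{\pm1},\partial_t,h_t$ maps $\M_s$ to $\M_{s'}$ for $s'<s\leq s_0$. So for any two words $Y,Y'$, the operator $Yc_tY'$ is bounded on $\M$ and continuous in $t$. It belongs to ${\cal K}$, because each $Y(v\otimes1)$ lies in $\M$.

\medskip
{\it The homotopy.} We drop the index $t$. The operator $F=\partial+h$ is invertible, since $F^2=1+h^2$ is unipotent. Put
$$h'=uhu^{-1},\qquad\nu=\partial h'h\partial+hh'.$$
The first term of $\nu$ has degree $0$ and square $0$, and the second has degree $2$. So $\nu$ is nilpotent. Modulo the algebraic ideal generated by $c_t$ we have $\partial h'\partial\equiv\partial$. Therefore
$$FuFu^{-1}\equiv\partial h'(\partial h+h\partial)+h\partial+hh'\equiv1+\nu.$$
Let $w_t$ be the restriction of $(1+\nu)^{-1}FuFu^{-1}$ to even degrees. Both $w_t-1$ and $w_t^{-1}-1$ are finite sums of terms $\pm Yc_tY'$. So $w_t$ is a path of invertible elements of $1+{\cal K}$. By a), $w_0=1$. Hence ${\rm ind}(w_1)=0$.

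\medskip
{\it The end point.} By c), the formula for $w_1$ also makes sense on the Hilbert module $\bar V\otimes B^+$, where $\pi$ is a $*$-representation of $B$. We approximated $w_1-1$ by using finite operators, Riemann sums and partial sums of the Neumann series. All of these converge in both settings. So ${\rm ind}(w_1)$ is the usual class of $w_1$ in $K_1({\cal K}(\bar V)\otimes B^+)$.

We may now move $h$ linearly to any bounded contraction of $\bar V$. As the complex is exact, $S=\partial+\partial^*$ is invertible, and we take $h=\partial^*S^{-2}$. This operator commutes with $u$ modulo compact operators. So $\nu$ is compact, and scaling it to zero leaves $FuFu^{-1}$. The involutions $\partial|S|^{-\lambda}+\partial^*|S|^{\lambda-2}$, $0\leq\lambda\leq1$, then deform $F$ to $S|S|^{-1}$.

Up to sign, ${\rm ind}(w_1)$ is therefore the image of $[u]$ under the element $(\bar V,S|S|^{-1})$ of $KK_G({\bf C},{\bf C})$. This element equals $\zeta-1$, where $\zeta$ is its compression to degrees $p\geq0$. Thus $[u]=\zeta[u]$. By d), $\zeta$ comes from $KK_G(C(Z),{\bf C})$, which proves the theorem.

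\head{2. Construction of a family of complexes on a fine hyperbolic graph.}

In this chapter $X$ is a connected hyperbolic graph which is {\it fine}: each edge lies on finitely many circuits of each length. A countable group $G$ acts on $X$ with finitely many orbits of edges and finite edge stabilizers. This is Bowditch's description of relative hyperbolicity [Bo]. The vertices of infinite valence form the $G$-set $\bigsqcup G/P_i$, the union being taken over the infinite $P_i$.

After subdivision, every edge has an end of finite valence. We fix a vertex $o$ of finite valence. In geometric expressions, an element $x\in G$ stands for the vertex $xo$.

\head{2.1 Angles.}

We write $[x,y]$ for a geodesic, $I(x,y)$ for the set of vertices on all geodesics from $x$ to $y$, and $(x|y)_z$ for the Gromov product.

Choose a $G$-invariant metric with finite balls on the set of edges. For a path $\gamma$, let $\Nb_r(\gamma)$ consist of its vertices and of the ends of all edges within distance $r$ of an edge of $\gamma$. Let $\dir_w(p)$ be the set of first edges of geodesics from $w$ to $p$. For $p,q\neq w$, put
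$$\angle_w(p,q)={\rm diam}\,(\dir_w(p)\cup\dir_w(q)).$$
Angles at $w$ satisfy the triangle inequality. There are constants $K_0$ and $D$ with the following properties [CD, \S1].

\medskip
(A1) If some geodesic from $p$ to $q$ avoids $w$, then $\angle_w(p,q)\leq K_0$.

(A2) Each edge of a side of a geodesic triangle is within distance $D$ of an edge of one of the two other sides.
\medskip

In particular $I(x,y)$ is finite, and so is the stabilizer of two distinct vertices. We may assume that all angles at vertices of finite valence are at most $K_0$. Since pairs of edges at distance at most $r$ form finitely many orbits, we also have:

\medskip
(A3) If $p,q$ are ends of two such edges, then $d(p,q)$ and all $\angle_w(p,q)$ are bounded in terms of $r$.
\medskip

Write $p\approx_rq$ if $d(p,q)\leq r$ and $\angle_w(p,q)\leq r$ for all $w\neq p,q$. When a vertex $z$ is given, the {\it level} of a vertex is its distance to $z$.

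\begin{lemma}\label{close}
There is $R\geq3K_0$ with the following properties.

1) If $q\in I(y,z)$ and $q'\in I(y',z)$ have the same level $l\leq(y|y')_z$, then $q\approx_Rq'$.

2) Let $p,q,q'$ have the same level $l>0$, and let $r,r'\geq R$. If $p\approx_rq\approx_{r'}q'$, then $p\approx_{r+r'}q'$. If $p\approx_rq$ and $e\in\dir_q(z)$, then $p\in\Nb_{K_0+r^2}(e)$. In particular, for given $q$ the number of such $p$ is bounded.
\end{lemma}

\pf By (A1), two vertices of level $l$ make an angle at most $2K_0$ at any other vertex $w$ of level $\geq l$, since their geodesics to $z$ avoid $w$.

In 1), $d(q,q')$ is bounded by hyperbolicity. A vertex of level $<l$ is avoided by $[q,y]$, $[y,y']$ and $[y',q']$, so the angle there is at most $3K_0$.

The first assertion of 2) follows from the triangle inequality and, at $w=q$, from the opening remark. For the second, if $p\neq q$ then $\angle_q(p,z)\leq K_0$, and consecutive edges of $[q,p]$ are at distance at most $r$.

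\head{2.2 A smoothed distance.}

We use a variant of the flows of Mineyev [M], Alvarez-Lafforgue [AL] and Chatterji-Dahmani [CD]. Fix an integer $L\geq2R$, large in terms of $D$, and a vertex $z$. For $0<l\leq d(y,z)$, let $\Sigma_l(y)$ be the set of $p$ of level $l$ such that $p\approx_Rq$ for some $q\in I(y,z)$ of level $l$. By lemma \ref{close}, it has at most $n_0$ elements for some constant $n_0$.

The {\it walk from $x$ to $z$} is defined as follows. If $d(x,z)<L$, it stays at $x$. Otherwise let $l_0$ be the largest multiple of $L$ not exceeding $d(x,z)$. Choose $y_{l_0}$ uniformly in $\Sigma_{l_0}(x)$, then $y_l$ uniformly in $\Sigma_l(y_{l+L})$, down to $l=L$.

Suppose that $y$ has level $l+L$ and is within distance $3R$ of a point of $I(x,z)$ of that level. Then $(y|x)_z\geq l$. So lemma \ref{close} shows that $\Sigma_l(y)$ contains all points of $I(x,z)$ of level $l$. By induction it also gives
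\begin{equation}\label{track}
y_l\approx_{2R}q\quad\hbox{for every }q\in I(x,z)\hbox{ of level }l.
\end{equation}
Put $R_1=2R+K_0$. It follows that $\angle_w(y,x)\leq R_1$ whenever $y$ is a position of the walk and $w$ has smaller level than $y$.

The {\it germ} of $y$ at $z$ is the pair formed by $\dir_z(y)$ and $\{y':z\in I(y,y')\}$. Let $\theta_x(z)$ be the law of the germ of the end point of the walk.

\begin{lemma}\label{theta}
1) $\Vert\theta_x(z)-\theta_{x'}(z)\Vert_1\leq Ce^{-c(x|x')_z}$.

2) If $\angle_w(x,z)>K_1=R_1+2K_0$, then $\theta_x(z)=\theta_w(z)$.
\end{lemma}

\pf 1) At each step with $l+L\leq(x|x')_z$, the sets in which the two walks choose have a common point. So the walks can be made to merge at that step with probability at least $1/n_0$.

2) Let $y$ be $x$, or a position of level greater than $d(w,z)$. Then $\angle_w(y,z)>2K_0$, so all geodesics from $y$ to $z$ contain $w$. Hence $\Sigma_l(y)=\Sigma_l(w)$ for $l\leq d(w,z)$. This settles the case $d(w,z)\geq L$.

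If $d(w,z)<L$, we show that the end point $y$ has the same germ as $w$. Clearly $\dir_z(y)=\dir_z(w)$, and $z\in I(y,y')$ implies $z\in I(w,y')$. Conversely, if $z\in I(w,y')$, then $\angle_w(z,y')\leq K_0$, so $\angle_w(y,y')>K_0$. Thus $w\in I(y,y')$, and so $z\in I(y,y')$.

\medskip
Let $y,y'$ be the end points of independent walks from $x$ and from $a$ to $z$. Put
$$\beta_z(x,a)={\mathbb P}[z\in I(y,y')],\qquad\rho(x,a)=\sum_z\beta_z(x,a).$$
Thus $\beta_z(x,a)$ is a bounded bilinear function of $\theta_x(z)$ and $\theta_a(z)$. The function $\rho$ is symmetric and $G$-invariant. It plays the part of the metric of Mineyev and Yu [MY], and its bilinear form is what we shall need in 2.5.

\begin{proposition}\label{rho}
1) We have $c(1+d(x,a))\leq\rho(x,a)\leq C(1+d(x,a))$, and $\rho$ is Lipschitz in each variable. For $b\in I(x,a)$, $\rho(x,a)=\rho(x,b)+\rho(b,a)+O(1)$.

2) If $d(x,x')\leq r$ and $d(a,a')\leq r$, then
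$$|\rho(x,a)-\rho(x',a)-\rho(x,a')+\rho(x',a')|\leq C_re^{-cd(x,a)}.$$

3) There is $K_2\geq K_1$ such that $\angle_w(x,a)>K_2$ implies $\rho(x,a)=\rho(x,w)+\rho(w,a)-1$.
\end{proposition}

\pf We first show that $\beta_z(x,a)>0$ implies $z\in\Nb_{2D}([x,a])$, for any geodesic $[x,a]$. Let $z\neq x,a$ lie on $[y,y']$. By (A2), an edge of $[y,y']$ at $z$ is within $2D$ of an edge of $[y,x]\cup[x,a]\cup[a,y']$. By (\ref{track}), the first and last of these geodesics are either trivial or at distance at least $L-R$ from $z$. For $L$ large, (A3) leaves only $[x,a]$.

Conversely, $\beta_z(x,a)\geq n_0^{-2}$ for $z\in[x,a]$, since each walk ends on this geodesic with probability at least $1/n_0$. This gives the two bounds in 1).

The Lipschitz property and 2) follow by summing lemma \ref{theta}.1 over the neighbourhoods of the geodesics involved. In 2), for instance, there are $O(1+d(x,a))$ terms, each at most $C_re^{-cd(x,z)-cd(z,a)}$.

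For the additivity, let $z\in\Nb_{2D}([x,b])$. Then $|\beta_z(x,a)-\beta_z(x,b)|\leq Ce^{-cd(z,b)}$, and $\beta_z(b,a)=0$ unless $d(z,b)$ is bounded. The other half of the geodesic is treated in the same way.

For 3), let $z\in\Nb_{2D}([x,w])$, $z\neq w$. By (A1) and (A3), $\angle_w(z,x)$ is bounded. So for $K_2$ large, $\angle_w(a,z)>K_1$ and $z\notin\Nb_{2D}([w,a])$. Hence $\beta_z(x,a)=\beta_z(x,w)$ and $\beta_z(w,a)=0$. The other side is symmetric. For $z=w$ all three probabilities equal $1$.

\head{2.3 The complex and its contraction.}

The relative Rips complex [B, Appendix A] is a contractible finite dimensional simplicial $G$-complex. It has the same vertices as $X$ and finitely many orbits of simplices, which we call {\it cells}. Let $V$ be its augmented chain complex, with the $\ell^1$ norm. Let $\rho(x,\sigma)$ be the mean of $\rho(x,b)$ over the vertices $b$ of $\sigma$. The function $\rho$ of 1.3 is $\rho(o,\cdot)$.

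For each cell $\sigma$ of positive dimension, choose an edge $e(\sigma)$ of $X$ with $\sigma\subset\Nb_C(e(\sigma))$, and an end $a(\sigma)$ of $e(\sigma)$ of finite valence. For a vertex put $a(\sigma)=\sigma$. The fibres of $a(\cdot)$ have bounded size.

Let $C_*$ be the augmented chain complex of the full simplex on the vertices of $X$. Fix a vertex $x$ and measure levels from $x$. Let every other vertex choose, uniformly and independently, a neighbour of smaller level. Let $f_l(b)$ be the first vertex of level $\leq l$ on the resulting path from $b$ to $x$. Let $\Pi_l$ be the antisymmetrization of the prism operator
$$[b_0,\dots,b_p]\mapsto\sum_i(-1)^i[f_{l-1}b_0,\dots,f_{l-1}b_i,f_lb_i,\dots,f_lb_p].$$
It is a chain homotopy between $f_l$ and $f_{l-1}$. So $h^x={\mathbb E}\sum_{l\geq1}\Pi_l$, with $h^x(1)=[x]$, is a contraction of $C_*$.

\begin{lemma}\label{prism}
Let $\sigma$ be a cell.

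1) A simplex occurring in $\Pi_l\sigma$ contains an edge $e=\{f_lb,f_{l-1}b\}$ with $b\in\sigma$, and lies in $\Nb_C(e)$. So these simplices form finitely many orbits.

2) If $\dim\sigma\geq1$ and $\angle_w(x,b)$ is large enough for some $b\in\sigma$, then $\Pi_l\sigma=0$ for $l\leq d(x,w)$.
\end{lemma}

\pf 1) The edge is the one with $b=b_i$ in the formula. The simplex has bounded diameter by hyperbolicity, so it is enough to bound its angles. Let $q,q'$ be two of its vertices, on the paths of $b,b'\in\sigma$, and let $w\neq q,q'$. If $w$ has level $\geq l$, it is avoided by $[q,x]$ and $[x,q']$. Otherwise it is avoided by $[q,b]$ and $[b',q']$, and $\angle_w(b,b')$ is bounded by (A3).

2) All the paths go through $w$. So $f_l\sigma\cup f_{l-1}\sigma$ has only two points.

\medskip
For $p\geq1$ the modules $C_p$ and $V_p$ are projective over ${\bf C}G$, because stabilizers are finite. So there are a $G$-chain map $\iota:C_*\rightarrow V$, equal to the identity in degrees $\leq0$, and a $G$-map $k$, zero in degrees $\leq0$, with $1-\iota=\partial k+k\partial$ on $V$. Then
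$$h=k+\iota h^o$$
is a contraction of $V$. The cells $\tau$ occurring in $h\sigma$ are at bounded distance from a geodesic from $o$ to $\sigma$. For any such pair, proposition \ref{rho} gives
\begin{equation}\label{drop}
\rho(o,\tau)-\rho(o,\sigma)\leq C-c\,d(\tau,\sigma).
\end{equation}

At a vertex of infinite valence, $\partial$ is unbounded on $\ell^2$, and conjugation by $e^{t\rho}$ does not cure this. We shall correct it by a change of basis in $V_0$.

Put $K_3=K_2+R_1+K_0$. For $w\neq x,a$, let $\kappa_w(x,a)$ be the probability that the end point $y$ of the walk from $x$ to $w$ satisfies $\angle_w(y,a)>K_3$. For $w\in\{x,a\}$ put $\kappa_w(x,a)=0$. This number is linear in $\theta_x(w)$, and depends on $a$ only through $\dir_w(a)$. It is $0$ if $\angle_w(x,a)\leq K_2+K_0$, and $1$ if $\angle_w(x,a)>K_3+R_1$. Define $J$ to be zero outside degree $0$, and
$$J[a]=\sum_w\kappa_w(o,a)[w].$$

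Let $w_1,w_2,\dots$ be the vertices with $\angle_w(x,a)>K_2$, listed from $x$ to $a$, and put $\kappa_i=\kappa_{w_i}(x,a)$. They lie on every geodesic from $x$ to $a$. So for $x=o$ we have $J[w_j]=\sum_{i<j}\kappa_i[w_i]$. A telescoping sum then gives, for $0\leq\lambda\leq1$,
\begin{equation}\label{inverse}
(1+\lambda J)^{-1}=1-M_\lambda,\qquad M_\lambda[a]=\sum_i\lambda\kappa_i\prod_{j>i}(1-\lambda\kappa_j)\,[w_i].
\end{equation}

\head{2.4 Gates.}

A test is now a function $\Phi(x,\sigma)$. For a function on any product set, $\Vert\Phi\Vert_\pi$ is the infimum of the $M$ such that $\Phi(x,\sigma)={\mathbb E}[f(x)f'(\sigma)]$ with $|f|\leq1$ and $|f'|\leq M$.

\begin{lemma}\label{pi}
1) $\Vert\cdot\Vert_\pi$ is an algebra norm.

2) Suppose that $\Phi$ is supported on rectangles ${\cal X}_i\times{\cal A}_i$, where the ${\cal X}_i$ are disjoint and the ${\cal A}_i$ are disjoint. Then its norm is the supremum of its norms on these rectangles.

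3) If the matrix $\Phi$ has rank at most $k$ and $|\Phi|\leq M$, then $\Vert\Phi\Vert_\pi\leq2kM$. If $\Phi$ is also real, then $\Vert F(\Phi)\Vert_\pi\leq C_k(1+M)^{k+1}\Vert F\Vert_{C^{k+1}}$.
\end{lemma}

\pf For 1), take mixtures and products of independent representations. For 2), multiply both factors on the $i$-th rectangle by the same random sign, independently for each $i$.

For 3), choose a basis of rows $\Phi(x_j,\cdot)$ whose determinant in the row space is nearly maximal. By Cramer's rule, $\Phi(x,\cdot)=\sum f_j(x)\Phi(x_j,\cdot)$ with $|f_j|\leq2$. For the last assertion, regard $F(\sum f_j\Phi(x_j,\sigma))$ as a function of $(f_j)\in[-2,2]^k$, cut it off smoothly, and expand it in a Fourier series.

\medskip
Fix a large integer $\Lambda$. A {\it gate of size $n$} is a rectangle ${\cal X}\times{\cal A}$ of pairs of vertices $(x,a)$, on which $|d(x,a)-n|\leq\Lambda$, and which is of one of three kinds.

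\medskip
(I) ${\cal X}$ or ${\cal A}$ is a single point.

(II) There is a vertex $w$ with $\angle_w(x,a)>\Lambda-2K_0$ for all its pairs.

(III) There are vertices $v,v'$ with $\Lambda-2<d(v,v')\leq\Lambda$ such that, for all its pairs,
$$d(x,a)\geq d(x,v)+d(v,v')+d(v',a)-C_0.$$

Here $C_0$ depends only on the hyperbolicity constant. In (II) and (III) we also require that $d(x,w)$, respectively $d(x,v)$, stays in an interval of length $2\Lambda$. We pull gates back by the map $(x,\sigma)\mapsto(xo,a(\sigma))$.

\begin{proposition}\label{gate}
Suppose that $\Phi(x,\sigma)$ has norm at most $b(n)$ on every gate of size $n$. Then $\Phi=\sum_n\Phi_n$, where $\Phi_n$ is supported on $|d(x,a(\sigma))-n|\leq\Lambda$ and $\Vert\Phi_n\Vert_\pi\leq C(1+n)b(n)$.
\end{proposition}

\pf Fix a rooted geodesic spanning tree of $X$, and let $x^l$ be the ancestor of $x$ at depth $l$. For a pair $(x,a)$, let $l$ be the largest integer such that $x^k$ and $a^k$ exist and $x^k\approx_\Lambda a^k$ for all $k\leq l$. Put
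$$v=x^l,\quad v'=a^l,\quad i=d(x,v),\quad j=d(a,v').$$
If $i,j>0$, the vertices $p=x^{l+1}$ and $p'=a^{l+1}$ do not satisfy $p\approx_\Lambda p'$. By lemma \ref{close}, the Gromov product of $x$ and $a$ at the root is then less than $l+1$. So in all cases $i+j-2\leq d(x,a)\leq i+j+\Lambda$.

Let $\Phi_n$ be the restriction of $\Phi$ to the pairs with $i+j=n$. It suffices to bound by $Cb(n)$ the part with given $i$ and $j$. Let ${\cal X}_v$ be the set of descendants of $v$ at distance $i$, and ${\cal A}_{v'}$ the set of descendants of $v'$ at distance $j$. By lemma \ref{close}, each $v$ occurs with boundedly many $v'$, and conversely. So the pairs $(v,v')$ split into boundedly many matchings. By lemma \ref{pi}.2 we may therefore fix $v$ and $v'$.

If $i=0$ or $j=0$, then ${\cal X}_v\times{\cal A}_{v'}$ is a gate of kind I. Otherwise we must bound $1_\Omega\Phi$, where $\Omega$ is the subset on which $p\approx_\Lambda p'$ fails. The relation $p\approx_\Lambda p'$ has bounded degree, so $\Vert1_\Omega\Vert_\pi\leq C$.

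Suppose that $d(v,v')>\Lambda-2$. By hyperbolicity, the Gromov products of $x,a$ and of $v,v'$ at the root differ by a bounded amount. So ${\cal X}_v\times{\cal A}_{v'}$ is a gate of kind III, and we are done.

Suppose that $d(v,v')\leq\Lambda-2$. Then $\Omega$ is the union of the sets $\Omega_w=\{\angle_w(p,p')>\Lambda\}$. By (A1), only vertices $w$ of a fixed geodesic $[v,v']$ occur, and they have depth at most $l$. So $\angle_w(x,a)>\Lambda-2K_0$ on $\Omega_w$.

Colour red or blue, at random, each set of edges at $w$ of diameter at most $K_0$. Given $x$, let $q$ be the (bounded) number of such sets whose union with $\dir_w(p)$ has diameter at most $\Lambda$. Put $f(x)=2^{q+1}$ if all of them are red, and $f'(a)=1$ if $\dir_w(p')$ is blue. Let $f$ and $f'$ vanish otherwise, and also when $p=w$, respectively $p'=w$. Then $1_{\Omega_w}={\mathbb E}[f(x)f'(a)]$, and the support of each product is a gate of kind II. Hence $\Vert1_{\Omega_w}\Vert_\pi\leq C$ and $\Vert1_{\Omega_w}\Phi\Vert_\pi\leq Cb(n)$. We conclude by writing
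$$1_\Omega=\sum_w1_{\Omega_w}\prod_{w'<w}(1-1_{\Omega_{w'}}).$$

\head{2.5 Bounded rank.}

\begin{lemma}\label{corridor}
For each $r$ there are $r_1,r_2$ with the following property. Let $d(v,v')\geq r_2$ and $W=\Nb_{r_1}([v,v'])$. Call {\rm type} of a vertex $z$ the function $d(\cdot,z)-d(v',z)$ on $W$, together with $d(v',z)$ modulo $L$. Suppose that
$$d(y,z)\geq d(y,v)+d(v,v')+d(v',z)-r.$$
Then there is a multiple $l_*$ of $L$, with $l_*-d(v',z)$ determined by the type, such that:

1) at level $l_*$, the geodesics and the walk from $y$ to $z$ are in $W$;

2) down to that level, these geodesics and the law of this walk depend on $z$ only through its type. So do $\dir_y(z)$ and $d(y,z)-d(v',z)$.
\end{lemma}

\pf We have $(y|v)_z\geq d(v,z)-r$ and $d(v,z)\geq d(v',z)+d(v,v')-r$. Consider the levels $l$ with $d(v',z)+r_1\leq l\leq d(v,z)-r_1$.

Take a vertex of level $l$ which is $\approx_{2R}$ to a point of $I(y,z)$ of that level. By lemma \ref{close}, it lies in a bounded neighbourhood $\Nb_C$ of the edge of $[v,z]$ leaving level $l$. By (A2), that edge is within $D$ of an edge of $[v,v']$, since $[v',z]$ is too far away. So for $r_1$ large the vertex is in $W$. Choose $l_*$ near the middle of this range of levels. Then 1) follows from (\ref{track}).

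The function $\tilde d=\min_{w\in W}(d(\cdot,w)+d(w,z))$ is determined by the type, up to the constant $d(v',z)$. It is at least $d(\cdot,z)$, with equality at every vertex having a geodesic to $z$ which meets $W$. This includes all vertices within $3R$ of a point of $I(y,z)$ of level $\geq l_*$, because their geodesics are in $W$ at level $l_*-3R$. So the geodesics and the sets $\Sigma_l$, down to level $l_*$, can be computed with $\tilde d$ in place of $d(\cdot,z)$.

\begin{lemma}\label{rank}
Fix $g\in G$, put $x'=xg$, and let $\Lambda$ be large. The following functions have bounded rank on every gate. The bound is independent of the gate, of the function $\varphi$, of $m$ and of $\lambda$.

1) $\rho(x',b)$, where $b$ is a vertex chosen in each cell $\sigma$.

2) $\varphi(h^x\sigma)$.

3) $\sum_w\varphi(w)\kappa_w(x',a)$, the same sum restricted to $d(x,w)=m$, and the tests of $M_\lambda$.
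\end{lemma}

\pf A gate of kind I has boundedly many rows or boundedly many columns.

Consider a gate of kind II. By (A3), each $b\in\sigma$ either equals $w$ or makes a large angle at $w$ with $x$ and with $x'$. So 1) follows from proposition \ref{rho}.3. In 2), all paths go through $w$. The terms $\Pi_l\sigma$ above $w$ depend only on $\sigma$, and the others vanish or depend only on $x$. In 3), $\kappa_w=1$. The $w_i$ and $\kappa_i$ before $w$ depend only on $x$. Those after $w$ depend only on $a$, by lemma \ref{theta}.2. For these last vertices $d(x,w_i)=d(x,w)+d(w,w_i)$, and $d(x,w)$ takes boundedly many values.

Consider now a gate of kind III. For 2), apply lemma \ref{corridor} to the geodesics from the vertices of $\sigma$ to $x$. The terms above level $l_*$, and the joint law of the positions at that level, depend only on $\sigma$ and on the type of $x$. These positions lie in $W$, and the remaining terms depend only on them and on $x$. There are boundedly many types and positions, so the rank is bounded.

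For 1) and 3), let $v''$ be a middle vertex of $[v,v']$. Put
$$Z_1=\Nb_{4D}([x',v]\cup[v,v'']),\qquad Z_2=\Nb_{4D}([v'',v']\cup[v',b])\setminus\Nb_{4D}([v,v'']).$$
The set $Z_1$ depends only on $x$, and $Z_2$ only on $\sigma$. They are disjoint for $\Lambda$ large, and by (A2) they cover $\Nb_{2D}([x',b])$.

For $z\in Z_2$, lemma \ref{corridor} applies to $x',v,v'',z$, with $r$ independent of $\Lambda$. It gives
\begin{equation}\label{markov}
\theta_{x'}(z)=\sum_{w\in W}p(x',{\rm type}(z),w)\,\theta^w(z),
\end{equation}
where $\theta^w(z)$ is the law obtained by continuing the walk from $w$. Grouping the $z$ by type, we see that $\sum_{z\in Z_2}\beta_z(x',b)$ has bounded rank. The sum over $Z_1$ is treated symmetrically. This proves 1).

For 3), where $b=a$, divide the gate into boundedly many rectangles on which $d(x,v)$ and the types of $x$, $x'$ and $a$ for the two half segments are constant. By lemma \ref{corridor}.2, the $w_i$ in $Z_1$ and their $\kappa_i$ then depend only on $x$. The $w_i$ in $Z_2$ and their distances to $x$ depend only on $a$. Since $\theta_{x'}(w_i)=\theta_{w_{i-1}}(w_i)$, so do their $\kappa_i$, except for the first one. That one has bounded rank by (\ref{markov}). Each function in 3) is a bounded sum of terms $f(x)f'(a)$, possibly multiplied by this coefficient; for $M_\lambda$ this is read off from (\ref{inverse}).

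\head{2.6 A family of tame complexes.}

By lemmas \ref{rank} and \ref{pi}, the function $F(\rho(x,\sigma))$ has norm at most $\poly(n)\Vert F\Vert_{C^k}$ on gates of size $n$. As $\rho$ is comparable to $1+d$, proposition \ref{gate} and (\ref{test}) give (H).

The tests of $h$, $J$ and $M_\lambda$ have bounded rank and size $O(1+n)$ on such gates. By the same argument and (\ref{drop}), these operators are tame, uniformly in $\lambda$. So is $\partial$, whose tests do not depend on $x$.

Fix $t_1>0$, to be chosen in 2.7. Our family has two parts. The first is $(\partial_t,h_t)$, $0\leq t\leq t_1$, in the notation of lemma \ref{witten}. The second consists of the conjugates of $(\partial_{t_1},h_{t_1})$ by $1+\lambda J_{t_1}$, $0\leq\lambda\leq1$. The family is continuous by lemma \ref{witten} and the resolvent identity.

\begin{proposition}\label{negl}
This family satisfies conditions a) and b) of theorem \ref{crit}.
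\end{proposition}

\pf Condition a) is clear. Fix $g\in G$ and a constant $K$, large in terms of $g$. Call a cell {\it straight} if $\angle_w(o,b)\leq K$ for all its vertices $b$ and all $w$. Each ball contains finitely many straight cells.

The coordinate forms are bounded on $\M_0$, by lemma \ref{pi}.2. So a tame operator with finitely many nonzero rows is finite. In particular $g(\partial_t)-\partial_t$ is finite in degree $0$.

In positive degrees, a test of $g(\partial_t)-\partial_t$ is a sum, over the faces $\tau$ of $\sigma$, of terms $\pm\varphi(\tau)(e^{t\Psi'}-e^{t\Psi})$. Here $\Psi=\rho(x,\tau)-\rho(x,\sigma)$, and $\Psi'$ is the same expression with $xg$ in place of $x$. On a gate of size $n$, the functions $\Psi$ and $\Psi'$ are bounded and have bounded rank, and $|\Psi'-\Psi|\leq Ce^{-cn}$ by proposition \ref{rho}.2. By lemma \ref{pi} the test has norm at most $Ce^{-cn}$ there. Proposition \ref{gate} gives
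\begin{equation}\label{decay}
\Vert(g(\partial_t)-\partial_t)\psi_n\Vert_0\leq Ce^{-cn}\quad\hbox{in positive degrees,}
\end{equation}
uniformly for $t\leq t_1$.

If $\sigma$ is not straight, then $\rho(o,\cdot)-\rho(go,\cdot)$ is constant on its vertices, by proposition \ref{rho}.3. So only straight cells give nonzero columns, and only their faces give nonzero rows. The operators in (\ref{decay}) are therefore finite. For small $\alpha$ their sum converges in ${\cal L}(\M_0,\M_\alpha)$, uniformly in $t$. This proves b) for the first part.

For the second part it suffices to show that $g(J_{t_1})-J_{t_1}$ is negligible. By proposition \ref{rho}.3, its entries are
$$(\kappa_w(go,a)-\kappa_w(o,a))\,e^{-t_1(\rho(w,a)-1)}.$$
By lemma \ref{theta}.2 they vanish unless $w$ is straight. So the rows with $d(o,w)=m$ form a finite operator.

For $m>d(o,go)$ we have $\angle_w(o,go)\leq K_0$, so $\angle_w(o,a)>K_2$ at every nonzero entry. This finite operator is then $e^{t_1\rho}J^{[m]}e^{-t_1\rho}$, where $J^{[m]}$ is formed by the same rows of $g(J)-J$. The tests of $J^{[m]}$ have bounded rank on gates by lemma \ref{rank}, and size at most $Ce^{-cm}$ by lemma \ref{theta}.1. Hence $\Vert J^{[m]}\psi_n\Vert_0\leq\poly(n)e^{-cm}$. By lemma \ref{witten} the conjugates satisfy the same bound. Their ranges lie in $V^{(Cm)}$, so their sum converges in ${\cal L}(\M_s,\M_\alpha)$ for small $\alpha$ and all $s>0$.

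\head{2.7 The end of the homotopy.}

Put $\partial'=(1+J)\partial(1-M_1)$ and $h'=(1+J)h(1-M_1)$. The family ends at $(\partial'_{t_1},h'_{t_1})$. Extend the map $e(\cdot)$ by choosing $e(a)\in\dir_a(o)$ for each vertex $a\neq o$. To $o$, and to the generator of $V_{-1}$, which we place at $o$, assign an edge at $o$. The fibres of $e(\cdot)$ have bounded size.

\begin{lemma}\label{chain}
The entries of $\partial'$ and $h'$ are bounded. If the entry at $(\tau,\sigma)$ is nonzero, then (\ref{drop}) holds, and $e(\sigma)$ is joined to $e(\tau)$ by at most $C(1+d(\tau,\sigma))$ steps of length at most $C$ in the metric on edges.
\end{lemma}

\pf Only the last assertion needs proof. It is clear for $\partial$ in degrees $\geq2$, for $k$, and for $h'$ in degree $-1$.

Measure levels from $o$. Call $w$ {\it sharp} if $\angle_w(o,b)$ exceeds a large constant for some $b\in\sigma$. Each $b\in\sigma$ then either equals $w$ or satisfies $\kappa_w(o,b)=1$. There are four remaining cases.

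The entry of $\partial'$ at a vertex is $\prod(1-\kappa_i)$. It vanishes if there is a sharp vertex.

In degree $1$, $\partial'[b,b']=(1+J)[b']-(1+J)[b]$. If $w$ is sharp, both terms agree with $(1+J)[w]$ at all levels up to that of $w$, and so cancel there.

In degree $0$, the edge between levels $l$ and $l-1$ occurs in $h^o(1-M_1)[a]$ with the factor $\prod(1-\kappa_i)$, taken over the $w_i$ of level $\geq l$. This vanishes if one of them is sharp.

In positive degrees, $\Pi_l\sigma=0$ if there is a sharp vertex of level $\geq l$, by lemma \ref{prism}.2.

So in each case $e(\tau)$ is close to an edge which is reached from some $b\in\sigma$, along a geodesic towards $o$, without passing a sharp vertex. Consecutive edges of this geodesic are at bounded distance. Since $b$ itself is not sharp, its first edge is close to $e(\sigma)$.

\medskip
Let $\bar X$ be Bowditch's compact metrizable space, formed by the Gromov boundary and the vertices of $X$ [Bo][B]. A sequence of vertices $p_n\neq v$ converges to the vertex $v$ when $\dir_v(p_n)$ leaves every finite set. Convergence to boundary points is the usual one. Removing the vertices of finite valence, which are isolated, leaves the Bowditch boundary $\Delta$.

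By (A1), if $\{p_n,q_n\}$ are distinct edges and $p_n$ converges, then $q_n$ has the same limit. So for $F\in C(\bar X)$ and any $r$, the oscillation of $F$ on $\Nb_r(e)$ tends to $0$ as $e$ leaves finite sets.

Let $Z$ be obtained from $\bar X$ by adding the cells of positive dimension as isolated points. A sequence of distinct cells converges when its vertices do. Then $Z$ is a compact metrizable $G$-space, and $Z\setminus\Delta$ is discrete with finite stabilizers.

\begin{proposition}\label{inj}
The map $K_*(C^*_r(G,A))\rightarrow K_*(C^*_r(G,C(Z)\otimes A))$ is injective for every $A$.
\end{proposition}

\pf We check c) and d) of theorem \ref{crit} for the $\ell^2$ norm, with $C(Z)$ acting diagonally.

By lemma \ref{chain}, each row and each column of $\partial'_{t_1}$ and $h'_{t_1}$ has at most $C^{1+j}$ nonzero entries with $d(\tau,\sigma)=j$, where $C$ does not depend on $t_1$. These entries are $O(e^{-ct_1j})$. For $t_1$ large, Schur's test shows that both operators are bounded, and that they are norm limits of their truncations to $d(\tau,\sigma)\leq j$. By the remark on oscillation, the truncations commute with $C(Z)$ modulo compact operators. This gives d).

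Let $T=g(\partial'_{t_1})-\partial'_{t_1}$. Apart from the row of $V_{-1}$, its nonzero rows are straight. Indeed, if a vertex $w$ is not straight, the row $w$ of $1+J_{t_1}$ is unchanged by $g$. It is supported on vertices which are not straight, and there the rows of $\partial_{t_1}$ are unchanged too.

So the operators $\sum_{m\leq n}\psi_mT$ are finite, and they converge to $T$ as required in b). Since $T$ is bounded from $\M_s$ to $\M_\alpha$ with $s<\alpha$, its entries with $d(\tau,\sigma)\leq j$ tend to $0$ as $\rho(o,\tau)\rightarrow\infty$. Hence $T$ is compact on $\ell^2$, and the same operators converge to it in the Hilbert operator norm.

\head{3. Proof of the Baum-Connes conjecture for hyperbolic and relatively hyperbolic groups.}

\noindent{\bf 3.1 Vanishing on the compactification.}

\bigskip
We keep the notation of chapter 2, with $G$ infinite. Let ${\cal F}$ be the family of subgroups which are virtually cyclic or conjugate into some $P_i$.

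We use the main theorem of [B], in the form given in the introduction of that paper. {\it There are an integer $N$, simplicial $G$-complexes $Y_n$ of dimension at most $N$ with isotropy groups in ${\cal F}$, and continuous maps $\mu_n:\Delta\rightarrow Y_n$, such that $\sup_z\Vert\mu_n(gz)-g\mu_n(z)\Vert_1\rightarrow0$ for each $g\in G$.}

\begin{lemma}\label{cover}
There are countable $G$-sets $I_0,\dots,I_{N+1}$ with stabilizers in ${\cal F}$, and continuous functions $\chi^n_v:Z\rightarrow[0,1]$ for $v\in\bigsqcup I_i$, with the following properties. For each $n$, finitely many are nonzero, $\max_v\chi_v^n=1$, and $\chi^n_v\chi^n_{v'}=0$ for $v\neq v'$ in the same $I_i$. For each $g$, $\sup_v\Vert g\chi^n_v-\chi^n_{gv}\Vert_\infty\rightarrow0$.
\end{lemma}

\pf For $i\leq N$, let $I_i$ be the set of $i$-simplices of all the $Y_n$. For a simplex $v$ of $Y_n$, let $\lambda_v$ be the positive part of the smallest coordinate of $\mu_n$ on $v$ minus its largest coordinate off $v$. At each point at most one $\lambda_v$ of each dimension is nonzero, and $\sum(1+\dim v)\lambda_v=1$. So the functions $\min(1,(2(N+1)^2\lambda_v-1)_+)$ have the required properties on $\Delta$. We keep only the countably many orbits which occur.

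Extend these functions to $Z$ by a nearest point retraction onto $\Delta$. Given finitely many $g$, almost equivariance persists outside a finite subset of $I_{N+1}=Z\setminus\Delta$. Choose a finitely supported $\omega:I_{N+1}\rightarrow[0,1]$, equal to $1$ on this subset and almost invariant under these $g$ in the uniform norm. An average of indicator functions of successive enlargements of the subset will do. Multiply the previous functions by $\min(1,2-2\omega)$, and add the functions $\min(1,2\omega(z))\delta_z$ for $z\in I_{N+1}$.

\medskip
For a $G$-set $I$, let ${\cal H}_I={\bf C}\delta_*\oplus\ell^2(I)$, with $\delta_*$ invariant. Let $c_0(I)$ act diagonally, and put
$${\cal C}(I)=\{f\in C_0(]0,1],{\cal K}({\cal H}_I)):\ f(1)\in c_0(I)\}.$$
There is an equivariantly semi-split extension
\begin{equation}\label{cone}
0\rightarrow C_0(]0,1[)\otimes{\cal K}({\cal H}_I)\rightarrow{\cal C}(I)\rightarrow c_0(I)\rightarrow0.
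\end{equation}
These algebras are in the spirit of those of Kasparov and Skandalis [KS]. For finite stabilizers, results like the next one are proved by controlled $K$-theory in [GWY].

\begin{proposition}\label{vanish}
If $A$ is weakly contractible and $P_i$-contractible for all $i$, then $K_*(C^*_r(G,A))=0$.
\end{proposition}

\pf By proposition \ref{inj}, it suffices to show that $B_Z=C^*_r(G,C(Z)\otimes A)$ has zero $K$-theory.

For $H\in{\cal F}$ and any $A'$ we have $K_*(C^*_r(H,A'\otimes A))=0$, by assumption or by [HK]. By Green's imprimitivity theorem, $K_*(C^*_r(G,c_0(I_i)\otimes A'\otimes A))=0$.

Let $\eta_i:C_0(]0,1[)\rightarrow{\cal C}(I_i)$ be multiplication by the projection on $\delta_*$. By (\ref{cone}), it induces an isomorphism in $K$-theory after tensoring with $A'\otimes A$ and taking the crossed product. Hence $\eta=\bigotimes\eta_i$ induces an isomorphism
$$K_*(C_0(]0,1[^{N+2})\otimes B_Z)\rightarrow K_*({\cal D}),\qquad{\cal D}=C^*_r\Big(G,\bigotimes_i{\cal C}(I_i)\otimes C(Z)\otimes A\Big).$$
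We show that this map is zero.

Fix $n$, $i$ and $z\in Z$. Let $\chi=\chi_v^n(z)$ be the largest value for $v\in I_i$. We deform $\eta_i$ in two steps. First rotate $\delta_*$ towards $\delta_v$, through the angle $\frac\pi2\min(1,2\chi)$. Then translate functions on $]0,1[$ to the right by an amount increasing to $(2\chi-1)_+$, and restrict them to $]0,1]$. A translation occurs only where the rotation has reached $\delta_v$. So all these maps are homomorphisms into ${\cal C}(I_i)$, and they depend continuously on $z$.

Their tensor product over $i$ is a path of homomorphisms
$$\Theta_n^\lambda:C_0(]0,1[^{N+2})\rightarrow\bigotimes_i{\cal C}(I_i)\otimes C(Z).$$
It starts at $\eta$. It ends at $0$, because at each $z$ one of the translations has length $1$.

For each $f$, the paths $\Theta^\lambda_n(f)$ are equicontinuous in $\lambda$. They commute with $C(Z)\otimes A$ and are asymptotically $G$-invariant as $n\rightarrow\infty$. So they asymptotically commute with $B_Z$. Therefore $f\otimes b\mapsto(\Theta^\lambda_n(f)b)_n$ defines a homotopy of homomorphisms into $\prod{\cal D}/\bigoplus{\cal D}$, from $\eta$ to $0$. The diagonal map from ${\cal D}$ to this quotient is injective in $K$-theory, so $\eta_*=0$.

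\head{3.2 Relatively hyperbolic groups.}

We prove part 2 of theorem \ref{main}. The case of a finite group $G$ is trivial. Let $A'$ be weakly contractible, and let $I$ be the set of vertices of infinite valence.

Let $P_i$ be infinite. It fixes one point $v$ of $I$ and has finite stabilizers elsewhere. So $c_0(I\setminus\{v\})\otimes A'$ is a direct sum of algebras induced from finite subgroups, and is $P_i$-contractible. The inclusion of the corner at $\delta_v$ in ${\cal K}({\cal H}_I)$ is a $KK_{P_i}$-equivalence. Hence so is the map
\begin{equation}\label{incl}
c_0(I)\otimes A'\rightarrow{\cal K}({\cal H}_I)\otimes A'.
\end{equation}
Its mapping cone ${\cal C}(I)\otimes A'$ therefore satisfies the hypotheses of proposition \ref{vanish}. So (\ref{incl}) induces an isomorphism on the $K$-theory of reduced crossed products by $G$.

By imprimitivity, and after rotating $\delta_v$ to $\delta_*$, this says that the inclusions $P_i\subset G$ induce an isomorphism
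$$\bigoplus_iK_*(C^*_r(P_i,A'))\rightarrow K_*(C^*_r(G,A')).$$
The finite $P_i$ contribute zero to this sum.

Now take $A'={\sf N}\otimes A$. By 1.1, the right hand side vanishes exactly when $G$ satisfies the conjecture with coefficients in $A$. The left hand side vanishes exactly when all the $P_i$ do.

Finally, the inclusions give a map from the long exact sequences of the triangle of 1.1 for the $P_i$ to the one for $G$. It is bijective at every third term. The exact sequence of the theorem follows by the usual diagram chase.

\head{3.3 Symmetric spaces of rank 1.}

\begin{theorem}\label{lie}
The isometry group $G$ of a rank one symmetric space $X$ of noncompact type satisfies the Baum-Connes conjecture with coefficients.
\end{theorem}

\pf We apply theorem \ref{crit}, with $Z$ the visual compactification of $X$.

\medskip
{\it The complex.} Let $V_p$ be the space of compactly supported $p$-dimensional currents whose coefficients lie in the Sobolev space $H^p$. Let $\partial$ be the boundary operator, and the total mass in degree $0$. On currents supported in a given ball, this augmented complex has a bounded contraction preserving that ball, namely Bogovski\u\i's operator [CM].

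Choose a cocompact lattice $\Gamma\subset G$ [Bor] and a smooth $\Gamma$-invariant partition of unity $(\chi_\gamma)$ with compact supports. Put $\Vert v\Vert=\sum_\gamma\Vert\chi_\gamma v\Vert_{H^p}$. The action of $G$ is continuous and uniformly bounded for this norm.

Fix $o\in X$ and a $\Gamma$-equivariant Borel map $y:G\rightarrow\Gamma$ with $d(y(x)o,xo)$ bounded. Chapter 2 applies to a Cayley graph of $\Gamma$, with any finite set of orbits of simplices as cells. We regard a test $\Phi$ as the function $(x,\gamma)\mapsto\Phi(x)\circ\chi_\gamma$, and pull gates back by $y$. Proposition \ref{gate} holds for these vector valued functions, with the same proof.

\medskip
{\it The function $\rho$.} Take a scalar product on the Lie algebra associated with the Cartan involution at $o$, and put
$$Q(xo,ao)=\Vert{\rm Ad}(x^{-1}a)\Vert^2_{HS},\qquad\rho=\log Q.$$
By the Cartan decomposition, $Q$ is a finite positive combination of exponentials of the distance $d$. So $\rho=c_0d+O(1)$ with $c_0>0$, and the derivative of $\rho$ with respect to $d$ is $c_0+O(e^{-cd})$.

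The functions $Q(x,\cdot)$ span a finite dimensional $G$-invariant space of analytic functions. The same is true of the forms $Q(x,\cdot)\,dQ(x',\cdot)$. On such a space, every $C^k$ norm on a ball of fixed radius is equivalent to the uniform norm on that ball, uniformly in its centre.

In any gate, all geodesics pass near a common vertex. By the Morse lemma, a gate of size $n$ therefore splits into $\poly(n)$ rectangles on each of which the distance in $X$ is constant up to a bounded error. On such a rectangle $Q=e^{\rho_0}Q_0$, with $\rho_0$ constant and $C^{-1}\leq Q_0\leq C$. As in lemma \ref{pi}.3,
$$Q_0(x,\cdot)=\sum_jf_j(x)Q_0(x_j,\cdot),\qquad|f_j|\leq2.$$
A Fourier expansion in $(f_j)$ bounds the norm of any smooth function of $Q_0$, viewed as a multiplier of the local Sobolev spaces. Applied to $F(\rho_0+\log Q_0)$, this gives (H).

\medskip
{\it The contraction.} Let $C_*$ and $h^y$ be as in 2.3, for the Cayley graph of $\Gamma$. There is a $\Gamma$-chain map $\iota:C_*\rightarrow V$ which is the identity in degree $-1$. Starting from $j_{-1}=1$ and $k_{-1}=0$, define
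$$j_p=\sum_\gamma[\gamma]\wedge j_{p-1}\partial\chi_\gamma,\qquad k_p=\sum_\gamma\gamma(b)\,(1-\iota j_p-k_{p-1}\partial)\chi_\gamma,$$
where $b$ is the contraction of a large ball around $o$. These maps are $\Gamma$-equivariant, bounded and of finite propagation. Moreover $j:V\rightarrow C_*$ is a chain map, and $1-\iota j=\partial k+k\partial$.

Using the invariant probability measure on $G/\Gamma$, define the contraction
$$h=\int_{G/\Gamma}g\big(k+\iota h^{y(g^{-1})}j\big)\,dg.\qquad\hbox{Then}\quad x(h)=\int_{G/\Gamma}g\big(k+\iota h^{y(g^{-1}x)}j\big)\,dg.$$
For each $g$, lemma \ref{rank}.2 and proposition \ref{gate} bound the tests of the integrand by $\poly(n)$ on the ball of radius $n$. The bound is uniform in $g$. By the Morse lemma, $h$ moves a current only within a bounded neighbourhood of the geodesics to $o$. So $h$ is tame. We use the family $(\partial_t,h_t)$, $0\leq t\leq t_1$.

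\medskip
{\it Condition b).} In degree $0$, $g(\partial_t)-\partial_t$ is finite. In positive degrees it is, up to sign, $t$ times the contraction with the form $d\rho(go,\cdot)-d\rho(o,\cdot)$.

Write $Q=Q(xo,\cdot)$ and $Q'=Q(xgo,\cdot)$. The tests involve the form $(Q\,dQ'-Q'\,dQ)/QQ'$. By negative curvature it has size $O(e^{-cd})$ at distance $d$ from $xo$. On our rectangles the numerator has bounded rank, and the denominator is handled as above. So (\ref{decay}) holds, even without loss of Sobolev order. The same estimates give continuity in $(t,g)$.

It remains to approximate $T=(g(\partial_t)-\partial_t)\psi_n$ by finite operators. Let $\triangle$ be the Hodge Laplacian and $S_\varepsilon=F(\varepsilon\sqrt\triangle)$, where $F$ is even, $F(0)=1$ and $\widehat F\in C_c^\infty$. The operator $S_\varepsilon$ commutes with $G$, is smoothing, and has propagation $O(\varepsilon)$. It tends to $1$ in norm as an operator from $H^p$ to $H^{p-1}$. So $S_\varepsilon T\rightarrow T$.

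The operator $S_\varepsilon T$ has a smooth compactly supported kernel, which is a limit in $C^\infty_c$ of finite sums of products. For a kernel or a linear form with support in a fixed ball, the norm on $\M_0$ is bounded by a $C^k$ norm. To see this, cut $G$ into $\Gamma$-translates of a bounded set, expand the test in a Fourier series in $x$ on each of them, and use lemma \ref{pi}.2. This gives the finite approximations.

\medskip
{\it Conditions c) and d).} Take the norm $\Vert(1+\triangle)^{p/2}v\Vert_{L^2}$ on $V_p$. The approximations just constructed converge for it too, and $g\mapsto g(\partial_{t_1})$ is norm continuous. The blocks $\chi_{\gamma'}h_{t_1}\chi_\gamma$ have norm $O(e^{-ct_1d(\gamma o,\gamma'o)})$. So for $t_1$ large, $h_{t_1}$ is bounded. So is $\partial_{t_1}$, since $e^{-t_1\rho}$ is then square integrable.

Let $F\in C(Z)$ act on $\bar V_p$ by $(1+\triangle)^{-p/2}F(1+\triangle)^{p/2}$. The smooth functions whose derivatives of positive order all vanish at infinity are dense in $C(Z)$. For these, the operator just defined differs from multiplication by $F$ by a compact operator, and $[\partial_{t_1},F]$ is compact by Rellich's lemma.

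\medskip
{\it Conclusion.} Let $A$ be weakly contractible. The extension $0\rightarrow C_0(X)\rightarrow C(Z)\rightarrow C(\partial X)\rightarrow0$ is equivariantly semi-split by the Poisson integral. Both $X$ and $\partial X$ are homogeneous spaces with amenable stabilizers. By imprimitivity and [HK], $K_*(C^*_r(G,C(Z)\otimes A))=0$. Theorem \ref{crit} now gives $K_*(C^*_r(G,A))=0$.

\head{3.4 Locally compact hyperbolic groups.}

We prove part 1 of theorem \ref{main}. Let $G$ be hyperbolic, that is, compactly generated with a hyperbolic word metric. If $G$ is amenable, [HK] applies.

Otherwise, by [CCMT, \S5], $G$ has a compact normal subgroup $W$ such that $G/W$ is either an open subgroup of the isometry group of a rank one symmetric space, or totally disconnected. In the first case theorem \ref{lie} applies to $G/W$. In the second, $G/W$ acts properly on its Cayley-Abels graph, which is hyperbolic and uniformly locally finite, so [L3] applies.

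The conjecture with coefficients passes from $G/W$ to $G$ by the extension theorem of [CEO, \S2], because preimages of compact subgroups are compact.

\bigskip\bigskip
\centerline{\bf Bibliography.}
\bigskip

[AL] A. Alvarez, V. Lafforgue, {\it Actions affines isom\'etriques propres des groupes hyperboliques sur des espaces $\ell^p$}, Expo. Math. 35 (2017).

[B] A. Bartels, {\it Coarse flow spaces for relatively hyperbolic groups}, Compos. Math. 153 (2017); arXiv:1502.04834.

[BCH] P. Baum, A. Connes, N. Higson, {\it Classifying space for proper actions and $K$-theory of group $C^*$-algebras}, Contemp. Math. 167 (1994).

[Bor] A. Borel, {\it Compact Clifford-Klein forms of symmetric spaces}, Topology 2 (1963).

[Bo] B. Bowditch, {\it Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).

[CCMT] P.-E. Caprace, Y. Cornulier, N. Monod, R. Tessera, {\it Amenable hyperbolic groups}, J. Eur. Math. Soc. 17 (2015).

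[CD] I. Chatterji, F. Dahmani, {\it Proper actions on $\ell^p$ spaces for relatively hyperbolic groups}, Ann. H. Lebesgue 3 (2020); arXiv:1801.08047.

[CEO] J. Chabert, S. Echterhoff, H. Oyono-Oyono, {\it Going-down functors, the K\"unneth formula, and the Baum-Connes conjecture}, Geom. Funct. Anal. 14 (2004).

[CM] M. Costabel, A. McIntosh, {\it On Bogovski\u\i\ and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. 265 (2010).

[GWY] E. Guentner, R. Willett, G. Yu, {\it Dynamical complexity and controlled operator $K$-theory}, Ast\'erisque 451 (2024).

[HK] N. Higson, G. Kasparov, {\it $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001).

[HLS] N. Higson, V. Lafforgue, G. Skandalis, {\it Counterexamples to the Baum-Connes conjecture}, Geom. Funct. Anal. 12 (2002).

[J1] P. Julg, {\it La conjecture de Baum-Connes \`a coefficients pour le groupe $Sp(n,1)$}, C. R. Acad. Sci. Paris 334 (2002).

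[J2] P. Julg, {\it The Bernstein-Gelfand-Gelfand complex for rank one semi simple Lie groups as a Kasparov module}, arXiv:1605.07408.

[JK] P. Julg, G. Kasparov, {\it Operator $K$-theory for the group $SU(n,1)$}, J. Reine Angew. Math. 463 (1995).

[JN] P. Julg, S. Nishikawa, {\it Slow exponential growth representations of $Sp(n,1)$ at the edge of Cowling's strip}, arXiv:2106.10536.

[K] G. Kasparov, {\it Lorentz groups: $K$-theory of unitary representations and crossed products}, Soviet Math. Dokl. 29 (1984).

[KS] G. Kasparov, G. Skandalis, {\it Groups acting on buildings, operator $K$-theory, and Novikov's conjecture}, $K$-Theory 4 (1991).

[L1] V. Lafforgue, {\it $K$-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum-Connes}, Invent. Math. 149 (2002).

[L2] V. Lafforgue, {\it Propri\'et\'e (T) renforc\'ee et conjecture de Baum-Connes}, Clay Math. Proc. 11 (2010).

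[L3] V. Lafforgue, {\it La conjecture de Baum-Connes \`a coefficients pour les groupes hyperboliques}, J. Noncommut. Geom. 6 (2012); arXiv:1201.4653.

[LD] H. Lajoinie-Dodel, {\it Strong bolicity and the Baum-Connes conjecture for relatively hyperbolic groups}, arXiv:2512.21169.

[LS] V. Lafforgue, M. de la Salle, {\it Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. 160 (2011).

[M] I. Mineyev, {\it Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. 11 (2001).

[MN] R. Meyer, R. Nest, {\it The Baum-Connes conjecture via localisation of categories}, Topology 45 (2006).

[MY] I. Mineyev, G. Yu, {\it The Baum-Connes conjecture for hyperbolic groups}, Invent. Math. 149 (2002).

[NP] S. Nishikawa, N. Petrosyan, {\it Dehn fillings, equivariant homology, and the Baum-Connes conjecture}, arXiv:2509.15070.

[O] N. Ozawa, {\it Weak amenability of hyperbolic groups}, Groups Geom. Dyn. 2 (2008).

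\end{document}
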